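\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\sT}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf The random attractor of the stochastic porous medium equation on $\R^d$ and the Gaussian free field}
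\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the random attractor of $dX=\Delta\Phi(X)\,dt+dW$ on $\R^d$ for spatially homogeneous noise with finite range of correlations. Homogeneous stationary solutions with finite energy per unit volume exist if and only if $d\ge3$. In that case each value $\rho$ of the conserved mean has its own attracting random point, and the point attractors on large bounded domains converge to one of these. Our main result is that the large-scale fluctuations of the attractor are those of a linear stochastic heat equation with a strictly positive effective diffusivity. In particular, the rescaled attractor converges to the Gaussian free field. This holds for $\Phi(r)=|r|^{p-1}r$ with any $p>1$, for noise of any strength, and also at the degenerate value $\rho=0$.
\end{abstract}

\noindent{\bf Mathematics Subject Classification}: Primary 60H15, 76S05; Secondary 37L55, 60K37, 35B27.

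\noindent{\bf Key words}: Stochastic porous medium equation, Random attractor, One force--one solution principle, Gaussian free field, Homogenization.

\section{Introduction}

Much is known about the long-time behaviour of stochastic porous media equations on a bounded domain. For additive noise and a strongly monotone nonlinearity, unique ergodicity was proved in \cite{DRRW}. Beyn, Gess, Lescot and R\"ockner \cite{BGLR} constructed the global random attractor and showed that in this case it is a single point. More general drifts and noises are treated in \cite{GLR,G13,FGS,DGT}. These arguments depend on the boundary, through which mass escapes. They also give little information on what the attracting point looks like.

In this paper we remove the boundary and describe the attractor of
\begin{equation}\label{spme}
dX_t=\Delta\Phi(X_t)\,dt+dW_t\qquad\text{on }\R^d,
\end{equation}
where $W$ is white in time and homogeneous in space, and $\Phi(r)=|r|^{p-1}r$ is the model case. There is no damping, and the spatial mean of $X$ is conserved. Among spatially homogeneous solutions with $p+1$ moments we prove the following.
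\begin{enumerate}
\item[(i)] For $d\le2$ there is no stationary solution. For $d\ge3$ and each $\rho\in\R$ there is a stationary solution $\eta^\rho$ that attracts, in the pullback sense, all initial data with mean $\rho$ (Theorem \ref{thm:attr}).
\item[(ii)] As the domain grows, the point attractors of \cite{BGLR} converge to $\eta^{\rho_*}$, where $\rho_*$ is the zero of $\bar\Phi(\rho):=\E\Phi(\eta^\rho_0)$ (Theorem \ref{thm:vol}).
\item[(iii)] The function $\bar\Phi$ is $C^1$, and $D(\rho):=\bar\Phi'(\rho)>0$ for every $\rho$ (Theorem \ref{thm:D}). The field
\[
L^{d/2-1}\big(\eta^\rho_{L^2t}(Lx)-\rho\big)
\]
converges, as $L\to\infty$, to the stationary solution of the linear heat equation with diffusivity $D(\rho)$ and space-time white noise. At a fixed time this is the Gaussian free field (Theorem \ref{thm:main}).
\end{enumerate}
Statement (iii) is the main result. It is not perturbative. In the model case with $\rho=0$ the noise strength can be scaled out and $\Phi'(\rho)=0$, so the limiting diffusion is produced entirely by the noise.

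Let us discuss related work. Well-posedness on unbounded domains, for data and noise of finite total energy, is proved in \cite{RRW,BRR}. That conservative dynamics with non-conservative noise should generate power-law correlations is a prediction of \cite{GLS}; see \cite{BFLR} for a physical analysis of \eqref{spme} in $d=1$. Statement (i) is a one force--one solution principle. Such principles are known for the Burgers equation on the line \cite{BCK,DGR}, and the classification of stationary states by a conserved quantity follows the pattern of \cite{FS}. Free field limits for gradient interface models were obtained in \cite{NS,GOS} by homogenizing the linearized dynamics. Those models are uniformly elliptic and have an explicit reversible measure. Gu and Li \cite{GL} treat a semilinear heat equation with weak noise in $d\ge3$, using the Clark--Ocone formula. The link between that formula and the representation used in \cite{NS} is explained in \cite{CF}. We know of no earlier proof of (i)--(iii) for a degenerate equation such as \eqref{spme}.

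We also start from the Clark--Ocone formula. The linearization of \eqref{spme} describes a particle with generator $\Phi'(X)\Delta$, which we study through the environment seen from the particle, as in \cite{PV}. The difficulty is that the particle might be trapped near $\{X=0\}$. That noise can compensate for degeneracy after averaging in time is an idea of \cite{MO,BR,Da} for lattice models in divergence form. Here it must be implemented in the continuum and with only $p+1$ moments. Our tool is the escape estimate of Theorem \ref{thm:escape}. It comes from testing the linearized equation with the modulus of $\int_r^1\Phi(X_t)dt$, whose Laplacian is given by the equation itself.

Section 2 fixes the framework. Sections 3 and 4 contain the proofs of (i) and (ii). The estimates for the linearized equation are proved in Section 5. They yield the effective diffusivity in Section 6 and the free field limit in Section 7. Section 8 contains some remarks on the scope of the results.

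\section{Basic notions and framework}

We write $\B_r$ for the ball of radius $r$ about the origin and $\la f,g\ra=\int fg\,dx$. The norm of $L^q(\R^d)$ is $|\cdot|_q$, and that of $L^q(\Omega)$ is $\|\cdot\|_q$. For $d\ge3$, $G$ is the Green function of $-\Delta$. The following is assumed throughout.

\begin{hypothesis}\label{hyp}
We have $\Phi\in C^1(\R)$, $\Phi(0)=0$, and for some $p>1$ and $c,C>0$,
\begin{equation}\label{H}
c|r|^{p-1}\le\Phi'(r)\le C(1+|r|^{p-1}),\qquad|\Phi(r)|\le C|r|\Phi'(r).
\end{equation}
The noise is $W_t=\vp*B_t$. Here $B$ is a two-sided cylindrical Wiener process on $L^2(\R^d)$, and $\vp\in C_c^\infty(\B_1)$ is even and nonnegative with $\int\vp=1$.
\end{hypothesis}

\begin{remark}
The first condition in \eqref{H} is the sufficient condition for a point attractor given in \cite[Section 5]{BGLR}. It implies
\begin{equation}\label{mono}
(r-s)(\Phi(r)-\Phi(s))\ge c|r-s|^{p+1}.
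\end{equation}
Examples are $|r|^{p-1}r$ and $r+|r|^{p-1}r$. Rescaling $x$ and $X$ preserves \eqref{H}, so the normalization of $\vp$ restricts neither the range nor the strength of the noise.
\end{remark}

Put $R=\vp*\vp$, $\vp_y=\vp(\cdot-y)$, $\sigma_\lambda^2=\la\vp,(\lambda-\Delta)^{-1}\vp\ra$ and $\sigma^2=\lim_{\lambda\downarrow0}\sigma^2_\lambda$. Then $\sigma<\infty$ if and only if $d\ge3$.

Our probability spaces carry a measurable, measure preserving action of $\R^d$. The action translates $B$ and preserves a filtration $(\F_t)$ for which $B$ is a Wiener process. The basic examples are the Wiener space $\Omega_B$, with its time shifts $\theta_t$, and the product of $\Omega_B$ with a translation invariant law of initial data. On $\Omega_B$ the action of $\Z^d$ is already ergodic. We identify a random variable $F$ with the \emph{homogeneous field} $x\mapsto F(x)$ of its translates, and $\I$ denotes the invariant $\sigma$-algebra.

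The operator $J_\lambda=\lambda(\lambda-\Delta)^{-1}$ is convolution with an even probability density. It is a symmetric contraction on each $L^q(\Omega)$. By the mean ergodic theorem, $J_\lambda F\to\E[F|\I]$ in $L^q$ as $\lambda\downarrow0$, for $1\le q<\infty$.

\begin{definition}
A \emph{solution} on $[s,\infty)$ is an adapted process of homogeneous fields, locally bounded in $L^{p+1}(\Omega)$, such that for each $t\ge s$, almost surely in the sense of distributions,
\[
X_t=X_s+\Delta\int_s^t\Phi(X_r)\,dr+W_t-W_s .
\]
We write $X^{s,\xi}$ for the solution with $X_s=\xi$. A \emph{point attractor with mean $\rho$} is a solution $\eta_t=\eta_0\circ\theta_t$, $t\in\R$, on $\Omega_B$ such that
\[
\lim_{s\to-\infty}\|X_t^{s,\xi}-\eta_t\|_1=0
\]
for every $\xi\in L^{p+1}(\Omega)$ that is independent of $B$ and satisfies $\E[\xi|\I]=\rho$.
\end{definition}

As in \cite{BGLR}, we regularize by resolvents. Let $\Delta_n=\Delta J_n=n(J_n-1)$ and $\Phi_n(r)=\int_0^r\Phi'((-n)\vee u\wedge n)\,du$, and consider
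\begin{equation}\label{reg}
dX^n_t=\Delta_n\Phi_n(X^n_t)\,dt+dW_t .
\end{equation}
This is a Lipschitz ordinary differential equation in the space of continuous functions of at most linear growth, and it is solved path by path. The functions $\Phi_n$ satisfy \eqref{H} uniformly in $n$, with $|r|^{p-1}$ replaced by $(|r|\wedge n)^{p-1}$. We put $\cE(F)=-\E[F\Delta_nF]$. The symbol of $-\Delta_n$ is $\psi_n(k)=|k|^2/(1+|k|^2/n)$, so
\begin{equation}\label{spec}
\|(J_n-1)F\|_2^2\le\cE(F)/n,\qquad\|F(z)-F\|_2^2\le C(1+|z|^2)\cE(F).
\end{equation}

\section{Estimates in $H^{-1}$ and well-posedness}

In this section $d\ge1$ is arbitrary. We carry the usual $H^{-1}$ estimate over to homogeneous fields, using the norms $Q_\lambda(F)=\E[F(\lambda-\Delta)^{-1}F]$.

\begin{lemma}\label{lem:ito}
Let $F$ be adapted and locally bounded in $L^{p+1}$, let $V$ be locally bounded in $L^{(p+1)/p}$, and let $\iota\in\{0,1\}$. Suppose that $F_t=F_s+\Delta\int_s^tV_rdr+\iota(W_t-W_s)$. Then $\E[F_t|\I]$ does not depend on $t$, and
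\begin{equation}\label{ito}
Q_\lambda(F_t)-Q_\lambda(F_s)=-2\int_s^t\E[(F_r-J_\lambda F_r)V_r]\,dr+\iota(t-s)\sigma_\lambda^2.
\end{equation}
If $\E[F_s|\I]=0$, then (with $0\cdot\infty=0$)
\begin{equation}\label{energy}
2\int_s^t\E[F_rV_r]\,dr\le\sup_{\lambda>0}Q_\lambda(F_s)+\iota(t-s)\sigma^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sK=(\lambda-\Delta)^{-1}$. For $u<v$ write $F_v-F_u=A+\iota\,\delta W$ with $\delta W=W_v-W_u$. Then $\sK A=(J_\lambda-1)\int_u^vV_rdr$. Multiplying by $\lambda$ and letting $\lambda\downarrow0$ gives the first claim. The same formula shows that $F$ is weakly continuous in $L^{p+1}$. Since $\delta W$ is independent of $\F_u$,
\[
Q_\lambda(F_v)-Q_\lambda(F_u)=\E[(F_u+F_v)\sK A]+\iota\,\E[\delta W\,\sK A]+\iota(v-u)\sigma_\lambda^2 .
\]
The middle term is $O((v-u)^{3/2})$. Summing over partitions with vanishing mesh gives \eqref{ito}, and $\lambda\downarrow0$ gives \eqref{energy}.
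\end{proof}

\begin{proposition}\label{prop:wp}
For each $\F_s$-measurable $\xi\in L^{p+1}$ there is exactly one solution $X^{s,\xi}$. For any two solutions, $t\mapsto\E(X_t-X_t')_+$ is nonincreasing. If $\xi$ is bounded and has continuous realizations, then $X^n\to X$ in $L^{p+1}([s,T]\times\Omega)$ for all $T$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{energy} and \eqref{mono}. Let $\xi$ be bounded and continuous. For nondecreasing $g$ we have $\E[g(X^n)\Delta_n\Phi_n(X^n)]\le0$, by the symmetry of $J_n$. It\^o's formula for $|X^n_t(0)|^q$, $q\ge2$, and for the primitive of $\Phi_n$ therefore gives
\[
\|X^n_t\|_q^2\le\|\xi\|_q^2+C_q(t-s),\qquad\sup_n\int_s^T\cE(\Phi_n(X_t^n))\,dt<\infty .
\]
By \eqref{spec}, $J_n\Phi_n(X^n)-\Phi(X^n)\to0$ in $L^2([s,T]\times\Omega)$. Apply \eqref{energy} with $F=X^n-X^m$ and $V=J_n\Phi_n(X^n)-J_m\Phi_m(X^m)$. By \eqref{mono}, the sequence $X^n$ is Cauchy in $L^{p+1}([s,T]\times\Omega)$. By the equation, $X^n_t$ also converges weakly in $L^{p+1}$ for every $t$, and the limit is a solution.

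For two solutions of \eqref{reg}, $X^n-X'^n$ and $\Phi_n(X^n)-\Phi_n(X'^n)$ have the same sign. Hence $\E(X^n_t-X'^n_t)_+\le\E(\xi-\xi')_+$, and this passes to the limit. For general $\xi$, truncate and mollify. The resulting solutions are locally bounded in $L^{p+1}$, and they are Cauchy in $L^1$ uniformly in time, so they converge to a solution. By uniqueness the contraction estimate can be restarted at any time.
\end{proof}

\begin{corollary}[Loss of memory]\label{cor:forget}
If $\E[X_s-X_s'|\I]=0$, then $\|X_t-X_t'\|_1\to0$ as $t\to\infty$.
\end{corollary}

\begin{proof}
Let $F=X_s-X_s'$, and let $X''$ start from $X_s'+J_\mu F$. Then $X_s-X''_s=(1-J_\mu)F$, and $Q_\lambda((1-J_\mu)F)\le\|F\|_2^2/\mu$. By \eqref{energy}, $\int_s^\infty\|X_t-X_t''\|_{p+1}^{p+1}dt<\infty$. Hence the nonincreasing function $\|X_t-X''_t\|_1$ tends to zero. Finally $\|X'_t-X''_t\|_1\le\|J_\mu F\|_1$, which tends to zero as $\mu\downarrow0$.
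\end{proof}

\section{Existence of the attractor and the infinite volume limit}

\begin{theorem}\label{thm:attr}
\begin{enumerate}
\item[(i)] If $d\le2$, no solution has a law that is independent of time.
\item[(ii)] If $d\ge3$, there is a unique point attractor $\eta^\rho$ for every mean $\rho\in\R$. The map $\rho\mapsto\eta_0^\rho$ is increasing and continuous in $L^{p+1}$, and $\|\eta^\rho_0-\rho\|_{p+1}\le C$. Moreover,
\begin{gather}
2\,\E[(\eta_0^\rho-\rho)\Phi(\eta_0^\rho)]=\sigma^2,\label{balance}\\
\lim_{T\to\infty}\frac1T\int_0^T\|X_0^{-r,\rho}-\eta_0^\rho\|_{p+1}^{p+1}\,dr=0 .\label{cesaro}
\end{gather}
\item[(iii)] If $d\ge3$, every translation invariant stationary law with finite moment of order $p+1$ is a mixture of the laws of the $\eta_0^\rho$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a stationary solution, \eqref{ito} gives $\sigma_\lambda^2\le4\|X\|_{p+1}\|\Phi(X)\|_{(p+1)/p}$ for all $\lambda$. This proves (i).

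Let $d\ge3$ and $Z_r=X_0^{-r,\rho}$. By \eqref{energy} and a shift in time,
\begin{equation}\label{zr}
\frac2T\int_0^T\E[(Z_r-\rho)\Phi(Z_r)]\,dr\le\sigma^2.
\end{equation}
Since $\E Z_r=\rho$, \eqref{mono} bounds $T^{-1}\int_0^T\|Z_r-\rho\|_{p+1}^{p+1}dr$. Along a sequence $T\to\infty$, the averages of $Z_r$ and $\Phi(Z_r)$ over $[0,T]$ converge weakly, in $L^{p+1}(\Omega_B)$ and $L^{(p+1)/p}(\Omega_B)$ respectively. The limits $\eta_0$ and $V_0$ are $\F_0$-measurable, and $\E\eta_0=\rho$. By H\"older's inequality they do not change if $[0,T]$ is shifted by a fixed amount. Hence $\eta_t=\eta_0\circ\theta_t$ and $V_t=V_0\circ\theta_t$ satisfy
\[
\eta_t=\eta_s+\Delta\int_s^tV_r\,dr+W_t-W_s .
\]
By stationarity and \eqref{ito}, $2\E[(\eta_0-J_\lambda\eta_0)V_0]=\sigma_\lambda^2$. By ergodicity $J_\lambda\eta_0\to\rho$, so $2\E[(\eta_0-\rho)V_0]=\sigma^2$. Together with \eqref{zr} this gives, as in Minty's argument,
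\[
\limsup\frac1T\int_0^T\E[(Z_r-\eta_0)(\Phi(Z_r)-\Phi(\eta_0))]\,dr\le\frac{\sigma^2}2-\E[(\eta_0-\rho)V_0]=0 .
\]
Thus \eqref{cesaro} holds along the sequence, and $V_0=\Phi(\eta_0)$. So $\eta$ is a solution and satisfies \eqref{balance}.

By Corollary \ref{cor:forget} and a shift in time, $\eta$ is a point attractor. It is therefore unique, and \eqref{cesaro} holds along the full limit. The moment bound follows from \eqref{balance} and \eqref{mono}. By comparison, $\eta^\rho$ increases with $\rho$. Hence $\|\eta_0^\rho-\eta_0^{\rho'}\|_1=|\rho-\rho'|$, and dominated convergence gives continuity in $L^{p+1}$.

For (iii), let $\xi$ have the given law and be independent of $B$, and put $\varrho=\E[\xi|\I]$. Apply Corollary \ref{cor:forget} to $X^{0,\xi}$ and $\eta^\varrho$.
\end{proof}

From now on $d\ge3$. By the theorem, $\bar\Phi(\rho)=\E\Phi(\eta_0^\rho)$ is an increasing homeomorphism of $\R$. Let $\rho_*$ be its zero; if $\Phi$ is odd, $\rho_*=0$.

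Let $\Lambda$ be a bounded smooth domain and $\Lambda_L=L\Lambda$. Consider \eqref{spme} on $\Lambda_L$ with zero Dirichlet conditions and the restricted noise. Let $\tilde\eta^L$ be its unique stationary variational solution. This is the point attractor of \cite[Section 5]{BGLR}; see also \cite{DRRW,GLR}.

\begin{theorem}\label{thm:vol}
As $L\to\infty$, $\ |\Lambda_L|^{-1}\int_{\Lambda_L}\E|\tilde\eta^L_0(x)-\eta_0^{\rho_*}(x)|^{p+1}dx\to0$.
\end{theorem}

\begin{proof}
Write $\tilde\eta=\tilde\eta_0^L$ and $\eta=\eta_0^{\rho_*}$, and let $[\,\cdot\,]$ denote the expectation of the average over $\Lambda_L$. The Dirichlet Green function is at most $G$. So It\^o's formula in $H^{-1}(\Lambda_L)$ gives $2[\tilde\eta\,\Phi(\tilde\eta)]\le\sigma^2$, and $[|\tilde\eta|^{p+1}]$ is bounded. Taking expectations in the equation gives $\E\Phi(\tilde\eta)=0$. By \eqref{balance}, $2[\eta\,\Phi(\eta)]=\sigma^2$.

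Let $\psi=\psi_0(\cdot/L)$ with $\psi_0\in C_c^\infty(\Lambda)$ and $0\le\psi_0\le1$. The quantity $\E\la\psi\tilde\eta^L_t,\sK\eta^{\rho_*}_t\ra$ does not depend on $t$. Computing its increments as in Lemma \ref{lem:ito}, we get
\[
[\Phi(\tilde\eta)\Delta(\psi\sK\eta)]+[\psi\tilde\eta\,(J_\lambda-1)\Phi(\eta)]+\sigma_\lambda^2[\psi]=0 .
\]
Here $\Delta(\psi\sK\eta)=\psi(J_\lambda-1)\eta+O(1/L)$ in $L^{p+1}(\Omega)$. Let $L\to\infty$, then $\lambda\downarrow0$, and then $\psi_0\uparrow1$. Since $J_\lambda\eta\to\rho_*$, $J_\lambda\Phi(\eta)\to0$ and $\E\Phi(\tilde\eta)=0$, we obtain $[\eta\,\Phi(\tilde\eta)+\tilde\eta\,\Phi(\eta)]\to\sigma^2$. Hence $\limsup\,[(\tilde\eta-\eta)(\Phi(\tilde\eta)-\Phi(\eta))]\le0$, and \eqref{mono} finishes the proof.
\end{proof}

\section{Estimates for the linearized equation}

We linearize only the regularized equation. To keep stationarity in time, we restart it periodically.

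For $j\in\mathbb N$, let $\tau$ be uniform on $[0,j)$, independent of $B$, and included in every $\F_t$. We call the times in $\tau+j\Z$ \emph{resets}. Let $X^{j,\rho}$ equal $\rho$ at each reset and solve \eqref{reg} with $n=n_j$ in between. This process is adapted and stationary in time. It is homogeneous, also conditionally on $\tau$. By \eqref{cesaro} and Proposition \ref{prop:wp}, we can fix $n_j\ge j$ so large that $X_0^{j,\rho}\to\eta_0^\rho$ in $L^{p+1}$ for all rational $\rho$. By monotonicity in $\rho$,
\begin{equation}\label{approx}
X_0^{j,\rho_j}\to\eta_0^\rho\quad\text{in }L^{p+1}\quad\text{whenever }\rho_j\to\rho .
\end{equation}
Fix such a sequence $\rho_j$ and write $X=X^{j,\rho_j}$, $n=n_j$ and $a=\Phi_n'(X)$. We always take $j$ large. Constants do not depend on $j$.

Let $\sT_{s,t}$ be the solution operator of
\begin{equation}\label{lin}
\partial_tw=\Delta_n(aw),
\end{equation}
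with the convention that $w$ is set to zero at each reset. Let $\sP_{s,t}$ be its adjoint. Then $\sP$ is the transition operator of a particle $Y$ that jumps at rate $na(t,Y_t)$ with jump law $J_n$ and is killed at resets. Expectations include the randomness of $Y$, and a killed particle contributes zero. For any deterministic starting point at time $s$ and any homogeneous $F\ge0$,
\begin{equation}\label{part}
\E F(Y_t)=\E[F\,\sT_{s,t}1],\qquad\E|Y_t-Y_s|^2\le2d\,\E\int_s^ta(r,Y_r)\,dr .
\end{equation}

Let $\cD$ be the Malliavin derivative with respect to $B$, with $\tau$ fixed. Since $\Phi_n'$ is bounded and continuous, differentiating \eqref{reg} gives
\[
\cD_{s,y}X_t=\sT_{s,t}\vp_y,\qquad s<t.
\]
We use the Gaussian integration by parts formula and the Clark--Ocone formula \cite[Section 1.3]{Nu}. The latter states that $F-\E[F|\tau]=\int\la\E[\cD_sF|\F_s],dB_s\ra$ for $F\in\mathbb D^{1,2}$.

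Put $G_nw=(-\Delta_n)^{-1}w=G*w+w/n$ and $q=\min\{2,p/(p-1)\}>1$.

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item[(i)] If $0\le w_s\in L^1\cap L^\infty$ and $w_t=\sT_{s,t}w_s$, then $G_nw_t$ is nonincreasing in $t$ and $2\int_s^\infty\la a,w_t^2\ra dt\le\la w_s,G_nw_s\ra$. In particular, $\E[a_0(0)|\cD X_0(0)|^2]\le C$.
\item[(ii)] If $w_t=\sT_{0,t}1$, then $\int_0^t\E[aw^2]dr\le t\,\E a$ and $\int_0^t\E[a^qw]dr\le Ct$.
\item[(iii)] For the same $w$, $\int_0^1\E[1_{\{a_r\le\delta\}}w_r]dr\le\omega(\delta)$, where $\omega$ is independent of $j$ and $\omega(0+)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\partial_tG_nw=-aw$, and hence $\partial_t\la w,G_nw\ra=-2\la a,w^2\ra$. By stationarity in space and time, $\E[a_0(0)|\cD X_0(0)|^2]=\E\int_0^\infty\la a,(\sT_{0,t}\vp)^2\ra dt$.

(ii) Condition on $\tau$ and stop at the first reset. With $v_t=\int_0^taw\,dr$ we have $w-1=\Delta_nv$. Hence
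\[
2\int_0^t\E[aw(w-1)]\,dr=-\cE(v_t)\le0 .
\]
Both claims follow by the Cauchy--Schwarz inequality, because $\E a^{2q-1}\le C$.

(iii) If $\delta$ is small, $a\le\delta$ implies $|X|\le\delta':=C\delta^{1/(p-1)}$. Choose $\kappa\in C^1$ with $1_{[-\delta',\delta']}\le\kappa'\le1$ and $|\kappa|\le2\delta'$. Let $g=1_{\B_{\ell+1}}$ with $\ell\ge1$, so that $\vp*g\ge1_{\B_\ell}$. Integration by parts gives
\begin{align*}
\E\Big[\kappa'(X_0(0))\int_0^1\sT_{-r,0}(\vp*g)(0)\,dr\Big]
&=\E[\kappa(X_0(0))\la g,B_0-B_{-1}\ra]\\
&\le C\delta'\ell^{d/2}.
\end{align*}
By homogeneity, \eqref{part} and (ii), $\E\,\sT_{-r,0}1_{\B_\ell^c}(0)\le C\ell^{-2}$. Add the two bounds, shift in time, and optimize in $\ell$.
\end{proof}

Let $\Omega_1$ be the event that there is no reset in $(0,1]$. For $r\in[0,1]$ put
\[
U_r=\int_r^1\Phi_n(X_t)\,dt,\qquad H_r=X_1-X_r-(W_1-W_r).
\]
On $\Omega_1$ we have $\Delta_nU_r=H_r$. The next lemma holds whatever the state at time $0$ is.

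\begin{lemma}\label{lem:anti}
There is $c_0>0$ such that $\PP(|U_0(x)|\ge c_0\,|\,\F_0)\ge c_0$ on $\Omega_1$, for every $x$.
\end{lemma}

\begin{proof}
Take $x=0$. Let $X'$ be the solution obtained when $B_r$ is replaced by $B_r+r1_{\B_2}$ on $[0,1]$. The function $h=\vp*1_{\B_2}$ is nonnegative and equals $1$ on $\B_1$. By comparison, $X'\ge X$. Thus $v_r=\int_0^r(\Phi_n(X')-\Phi_n(X))dt$ is nonnegative, and
\[
X_r'-X_r=rh+\Delta_nv_r .
\]
By \eqref{H} there is $\gamma_0>0$ such that $\partial_rv\ge\gamma_0$ wherever $X'-X\ge1/4$.

Fix $b\in C_c^\infty(\B_1)$ with $0\le b\le1=b(0)$. Fix $0<\epsilon<\gamma_0$ with $\epsilon|\Delta b|_\infty\le1/4$. We claim that $v_r\ge\epsilon(r-\frac12)_+b$. Otherwise the difference has a negative minimum at some $(r,x)\in(\frac12,1]\times\B_1$. At this point $\partial_rv\le\epsilon$ and $\Delta_nv\ge-1/4$. The second inequality gives $X'-X\ge1/4$, so $\partial_rv\ge\gamma_0$, a contradiction.

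Hence the shift increases $U_0(0)$ by at least $\epsilon/2$. So $A=\{|U_0(0)|\ge\epsilon/4\}$ occurs for the original noise or for the shifted one. By the Cameron--Martin formula and the Cauchy--Schwarz inequality, $1\le\PP(A|\F_0)+C\,\PP(A|\F_0)^{1/2}$.
\end{proof}

To localize in space we need to measure the size of $X$. Let $\Psi(r)=\int_0^{|r|}u(u\wedge n)^{p-1}du$. This function is convex, and uniformly in $n$ it satisfies
\begin{equation}\label{young}
\begin{gathered}
\Psi(\lambda r)\le\lambda^{p+1}\Psi(r)\quad(\lambda\ge1),\qquad\Psi'^2\le C\Psi\,\Phi_n',\\
|r|+|\Phi_n(r)|+\Phi_n'(r)s^2\le C(1+\Psi(r)+\Psi(s)).
\end{gathered}
\end{equation}
For $L\ge4$ let $e_L(x)=e^{-|x|/L}$, and define
\begin{gather*}
\cZ=L^{-d}\int_0^1\big\la e_L,1+\Psi(X_r)+\Psi(X_1)+\Psi(W_1-W_r)\big\ra dr,\\
\cZ_t=\E[\cZ|\F_0]\circ\theta_t .
\end{gather*}
Then $\cZ\ge c$ and $\E\cZ\le C$.

\begin{theorem}[Escape from the degenerate set]\label{thm:escape}
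\begin{enumerate}
\item[(i)] Let $z_0\ge0$ be a bounded, $\F_0$-measurable homogeneous field, and let $z_r=\sT_{0,r}z_0$. With $\Xi_r=|X_r|+|H_r|$,
\[
\E[z_01_{\Omega_1}]\le C\int_0^1\E[a_rz_r\Xi_r]\,dr .
\]
\item[(ii)] Let $z_r\ge0$ be random functions in $L^1\cap L^\infty$. Suppose that $z_0$ is $\F_0$-measurable and that $\partial_rz\ge\Delta_n(az)$ on $[0,1]$ when $\Omega_1$ occurs. Then for $K\ge1$, on $\Omega_1\cap\{\cZ_0\le K\}$,
\[
\Big(\int_{\B_{3L}}z_0\,dx\Big)^2\le CK^{p+1}L^d\;\E\Big[\int_0^1\la e_L,a_rz_r^2\ra dr\,\Big|\,\F_0\Big].
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We use Kato's inequality $\Delta_n|F|\ge-|\Delta_nF|$ and the bound $|\partial_rU|=|\Phi_n(X)|\le Ca|X|$. On $\Omega_1$ they give
\[
\frac d{dr}\E[z_r|U_r|\,|\,\tau]\ge-C\,\E[a_rz_r\Xi_r|\tau].
\]
Since $U_1=0$, (i) follows from Lemma \ref{lem:anti}.

For (ii), choose $\vartheta\in C_c^\infty(\B_{4L})$ with $1_{\B_{3L}}\le\vartheta\le1$ and $L|\nabla\vartheta|+L^2|\Delta\vartheta|\le C$. The same computation with $|\vartheta U_r|$, now path by path, gives
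\begin{equation}\label{path}
\la z_0,\vartheta|U_0|\ra\le C\int_0^1\la a_rz_r,\Xi_r'\ra dr,\qquad\Xi'=\vartheta|X|+|\Delta_n(\vartheta U)| .
\end{equation}
Let $V=J_nU=U+H/n$. Then $\Delta V=H$, and
\[
\Delta_n(\vartheta U)=\vartheta H+J_n(2\nabla\vartheta\cdot\nabla V+V\Delta\vartheta).
\]
Represent $V$ by means of a Newtonian kernel cut off at distance $L$. On $\B_{4L}$ this gives
\[
L^{-1}|\nabla V|+L^{-2}|V|\le C\,k_L*(1_{\B_{5L}}|H|)+CL^{-d}\int_{\B_{5L}}(|U|+|H|),
\]
where $k_L$ is the probability density proportional to $|x|^{1-d}1_{\B_L}$. By \eqref{young}, $L^{-d}\int_{\B_{5L}}|U_r|\le C\cZ$. Moreover $J_n(e_L^{-p})\le C$ on $\B_{4L}$. So \eqref{young} and Jensen's inequality yield
\begin{align*}
\int_0^1\la e_L^{-1},a\,\Xi'^2\ra dr
&\le C\int_0^1\Big(\la e_L,1+\Psi(X_r)\ra+\la e_L^{-p},\Psi(\Xi_r')\ra\Big)dr\\
&\le CL^d\cZ^{p+1}.
\end{align*}
Let $A=\{\cZ\le2K/c_0\}$. On $\{\cZ_0\le K\}$ we have $\PP(A^c|\F_0)\le c_0/2$. Hence $\E[1_A|U_0(x)|\,|\,\F_0]\ge c_0^2/2$ for all $x$, by Lemma \ref{lem:anti}. Multiply \eqref{path} by $1_A$, apply the Cauchy--Schwarz inequality with weight $e_L$, and condition on $\F_0$.
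\end{proof}

\section{The effective diffusivity}

We now prove a law of large numbers for the clock $\int a(r,Y_r)dr$ of the particle. The first step is to show that no mass accumulates where $a$ is small.

\begin{definition}
Let $\pi=\pi^j$ be bounded, nonnegative, adapted fields, stationary in space and time. They may be defined only along a subsequence of $j$. We call them \emph{quasi-invariant} if, for some $\lambda=\lambda_j\to0$,
\[
\E[\pi|\tau]\le1,\qquad\E\pi\to1,\qquad\E[a\pi^2]\le\E a,\qquad\sT_{0,r}\pi_0\le e^{\lambda r}\pi_r\quad(r\ge0).
\]
\end{definition}

These properties imply $\E[a^q\pi]\le C$, and $\|\sT_{0,r}\pi_0-\pi_r\|_1\to0$ locally uniformly in $r$. By Lemma \ref{lem:lin}(ii) and its proof, there are two examples:
\begin{equation}\label{ex}
\pi_t=\lambda\int_0^\infty e^{-\lambda r}\,\sT_{t-r,t}1\,dr\quad(\lambda\to0,\ \lambda j\to\infty),\qquad\pi_t=\partial_\rho X_t^{j,\rho}\big|_{\rho=\rho_j}.
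\end{equation}
The second is the solution of \eqref{lin} that starts from $1$ at the last reset.

\begin{lemma}\label{lem:ui}
For quasi-invariant $\pi$, $\ \lim_{\delta\downarrow0}\limsup_j\E[\pi1_{\{a\le\delta\}}]=0$. In particular, the $\pi^j$ are uniformly integrable.
\end{lemma}

\begin{proof}
The second claim follows from the first and $\E[a\pi^2]\le C$. Suppose that the first fails. Then along a subsequence, $\E[\pi1_{\{a\le\delta\}}]$ converges for every $\delta\in\{1,\frac12,\frac13,\dots\}$, and the infimum $m$ of these limits is positive. Below, $\delta$, $\delta'$ and $\delta_0$ belong to this set.

Given $\epsilon>0$, choose $\delta_0$ and then $M$ so that $z_0=\pi_0(1-1_{\{a_0>\delta_0,\,\pi_0\le M\}})$ satisfies
\[
m\le\liminf_j\E z_0\le\limsup_j\E z_0\le m+\epsilon .
\]
Put $z_r=\sT_{0,r}z_0$. Since $\sT_{0,r}\pi_0\le z_r+M\sT_{0,r}1$, Lemma \ref{lem:lin}(iii) gives
\[
\liminf_j\int_0^1\E[z_r1_{\{a_r\le\delta'\}}]\,dr\ge m-M\omega(\delta').
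\]
Letting $\delta'\downarrow0$, we find $\limsup_j\int_0^1\E[z_r1_{\{a_r>\delta\}}]dr\le\epsilon$ for every $\delta$.

Now apply Theorem \ref{thm:escape}(i). On $\{a>\delta,\ a\Xi\le K\}$ use the last bound. On the complement use $z_r\le2\pi_r$ and the Cauchy--Schwarz inequality. This gives
\[
m\le CK\epsilon+C\limsup_j\Big(\int_0^1\E\big[a\,\Xi^2(1_{\{a\le\delta\}}+1_{\{a\Xi>K\}})\big]dr\Big)^{1/2}.
\]
By \eqref{approx}, the variables $a\Xi^2$ are uniformly integrable. Let $\epsilon\downarrow0$, and then $\delta\downarrow0$ and $K\to\infty$. We get $m=0$, a contradiction.
\end{proof}

For $S\in\mathbb N$ and $0\le t\le S$ define
\[
A_t=\int_t^S\sP_{t,r}a_r\,dr,\qquad b_S=S^{-1}\E[A_0|\F_0].
\]
Thus $b_S$ is the expected speed of the clock over $[0,S]$, given the past.

\begin{theorem}\label{thm:D}
The function $\bar\Phi$ is continuously differentiable, and $D=D(\rho):=\bar\Phi'(\rho)>0$ for all $\rho\in\R$. For every quasi-invariant $\pi$,
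\begin{equation}\label{lln}
\lim_{S\to\infty}\limsup_j\E[\pi_0|b_S-D|]=0 .
\end{equation}
\end{theorem}

\begin{proof}
\textbf{Step 1: $b_S$ varies slowly in space.} Between resets, $-\partial_tA=ay$ with $y=1+\Delta_nA$. Just before a reset, $A$ vanishes. Since $2ay(1-y)\le a-ay^2$,
\[
\cE(A_t)+\int_t^S\E[ay^2]\,dr\le S\,\E a .
\]
By \eqref{spec} and the Cauchy--Schwarz inequality, for $t\le1$,
\begin{equation}\label{slow}
\|A_t(z)-A_t\|_2\le C(1+|z|)\sqrt S,\qquad\|(A_t-A_0)1_{\Omega_1}\|_1\le C\sqrt S .
\end{equation}
Lemma \ref{lem:lin}(ii) and quasi-invariance also give $\|A_t\|_q\le CS$ and $\E[\pi_0b_S^q]\le Ce^{\lambda S}$.

\textbf{Step 2: $b_S$ is close to a functional of $\eta^\rho$.} Put
\[
\beta_S=\E\Big[\la\vp,B_1-B_0\ra\,\frac1S\int_0^S\!\!\int_{\B_S}\Phi(\eta^\rho_r)\,dx\,dr\,\Big|\,\F_0\Big]\in L^1(\Omega_B).
\]
By \eqref{approx}, $\beta_S$ is the $L^1$-limit of the same expression with $\Phi_n(X)$ in place of $\Phi(\eta^\rho)$. After integration by parts, that expression equals
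\[
\frac1S\int_0^1\E\Big[\int_t^S\la a_r\sT_{t,r}R,1_{\B_S}\ra dr\,\Big|\,\F_0\Big]dt .
\]
A particle started from the density $R$ lies outside $\B_S$ at time $r\le S$ with probability at most $C/S$. So by H\"older's inequality, removing $1_{\B_S}$ costs at most $CS^{-(1-1/q)}$ in $L^1$. The inner integral then becomes $\la R,A_t\ra$. With \eqref{slow} we conclude that
\begin{equation}\label{beta}
\lim_{S\to\infty}\limsup_j\|b_S-\beta_S\|_1=0,\qquad\lim_{S\to\infty}\|\beta_S(z)-\beta_S\|_1=0\quad(z\in\R^d).
\end{equation}

\textbf{Step 3: $\beta_S$ converges to a constant.} For $\F_0$-measurable $F$ let $\Pi F=\E[\sP_{0,1}(F\circ\theta_1)|\F_0]$. Then
\[
b_S=\frac1S\sum_{i<S}\Pi^ib_1,\qquad\E[\pi_0|\Pi F|^q]\le e^\lambda\,\E[\pi_0|F|^q].
\]
Pass to a subsequence along which $\lim_j\E[\pi_0|P(\Pi)b_1|^q]^{1/q}$ exists for every polynomial $P$. This limit is a seminorm on the polynomials. The associated Banach space is uniformly convex, by Clarkson's inequalities, and multiplication by the variable acts on it as a contraction. By the mean ergodic theorem in reflexive spaces, Ces\`aro means converge. Therefore
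\[
\lim_{S,S'\to\infty}\limsup_j\E[\pi_0|b_S-b_{S'}|]=0 .
\]
By Lemma \ref{lem:ui} we may also assume that $\E[\pi_0|B]$ converges weakly in $L^1(\Omega_B)$ to some $\pi^\infty$ with $\E\pi^\infty=1$. Uniform integrability and \eqref{beta} give
\[
\E[\pi^\infty(1\wedge|\beta_S-\beta_{S'}|)]\to0\qquad(S,S'\to\infty).
\]
So $\beta_S$ is Cauchy in probability on the set $\{\pi^\infty>0\}$. By \eqref{beta} the same is true on each translate of this set. By ergodicity, countably many translates cover $\Omega_B$ up to a null set. Hence $\beta_S$ converges in probability. The limit is translation invariant by \eqref{beta}, so it is a constant $D(\rho)$.

This constant does not depend on $\pi$, on the sequence $\rho_j$, or on the subsequence, because $\beta_S$ does not. Now \eqref{lln} follows from \eqref{beta}, the uniform integrability of $\pi$, and the bound on $\E[\pi_0b_S^q]$.

\textbf{Step 4: identification of $D$.} For fixed $S$, H\"older's inequality gives
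\[
\E[\pi_0b_S]=\frac1S\int_0^S\E[a_r\sT_{0,r}\pi_0]\,dr=\E[a\pi]+o(1).
\]
Thus $\E[a\pi]\to D(\rho)$. By Lemma \ref{lem:ui}, $\liminf_j\E[a\pi]\ge\delta/2$ for small $\delta$, so $D(\rho)>0$.

Finally let $\bar\Phi_j(\rho)=\E\Phi_n(X_0^{j,\rho})$, which converges to $\bar\Phi(\rho)$. The second example in \eqref{ex} shows that $\bar\Phi_j'(\rho_j)\to D(\rho)$ whenever $\rho_j\to\rho$. Hence $D$ is continuous and $\bar\Phi_j'\to D$ locally uniformly. So $\bar\Phi'=D$.
\end{proof}

For $f\in C_c^\infty(\R^d)$ we write $f_L=L^{-d}f(\cdot/L)$.

\begin{corollary}[Homogenization]\label{cor:hom}
Let $t>0$, $T=tL^2$ and $Y_0=0$. For $k\in\R^d$ put $m=\E[e^{ik\cdot Y_T/L}|\F_0]$. Then
\begin{gather}
\lim_{L\to\infty}\limsup_j\|m-e^{-D|k|^2t}\|_1=0,\label{char}\\
\lim_{L\to\infty}\limsup_jL^d\,\E\big|\E[\sP_{0,T}f_L|\F_0]-e^{DT\Delta}f_L\big|_2^2=0 .\label{hom}
\end{gather}
The quantity in \eqref{hom} is always at most $4|f|_2^2$.
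\end{corollary}

\begin{proof}
By homogeneity and Plancherel's theorem, the quantity in \eqref{hom} is the integral of $\|m-e^{-D|k|^2t}\|_2^2$ against $|\hat f(k)|^2dk$, with the unitary Fourier transform. Since $|m|\le1$, it suffices to prove \eqref{char}. For this it is enough to consider sequences $L,j\to\infty$ with $T/j\to0$. We may then discard the $\tau$-measurable event of a reset in $(0,2T]$.

Let $\psi=\psi_n(k/L)$, so that $\psi T\to|k|^2t$. Put $F_r=\exp(\psi Dr+ik\cdot Y_r/L)$. By Dynkin's formula,
\[
e^{\psi DT}m-1=-\psi\,\E\Big[\int_0^TF_r\,(a(r,Y_r)-D)\,dr\,\Big|\,\F_0\Big].
\]
Fix $S$. By \eqref{part} and Lemma \ref{lem:lin}(ii), we have $\int_0^{2T}\E a(r,Y_r)^qdr\le CT$. We also have $\int_0^T\E|F_{r+u}-F_r|dr=o(T)$, uniformly in $u\in[0,S]$. By H\"older's inequality we may therefore replace $a(r,Y_r)$ by $S^{-1}\int_r^{r+S}a(u,Y_u)du$, with a total error $o(1)$ in $L^1$.

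Conditioning on $\F_r$ and on the path of $Y$ up to time $r$ turns this average into $(b_S\circ\theta_r)(Y_r)$. Hence
\begin{align*}
\|e^{\psi DT}m-1\|_1&\le\frac CT\int_0^T\E\big[|b_S\circ\theta_r-D|\,\sT_{0,r}1\big]dr+o(1)\\
&\le C\,\E[\pi_0|b_S-D|]+o(1),
\end{align*}
where $\pi$ is the first example in \eqref{ex} with $\lambda=1/T$. Now use \eqref{lln}.
\end{proof}

\section{Gaussian fluctuations of the attractor}

Fix $\rho$, take $\rho_j=\rho$, and let $D=D(\rho)$. The linear equation $d\cU=D\Delta\cU\,dt+dW$, driven by the same noise, has the stationary solution
\[
\cU_t=\int_{-\infty}^te^{D(t-s)\Delta}dW_s .
\]

\begin{theorem}\label{thm:main}
Assume Hypothesis \ref{hyp} and $d\ge3$. For every $\rho\in\R$ and $f\in C_c^\infty(\R^d)$,
\[
\cR_L(f):=L^{d/2-1}\la\eta_0^\rho-\rho-\cU_0,f_L\ra\to0\quad\text{in probability as }L\to\infty .
\]
Consequently, $L^{d/2-1}(\eta^\rho_{L^2t}(Lx)-\rho)$ converges to the stationary centred solution of $du=D(\rho)\Delta u\,dt+dB$, jointly in law at finitely many times and test functions. In particular, its limit at a fixed time is the Gaussian free field with covariance $G(x-y)/(2D(\rho))$.
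\end{theorem}

Corollary \ref{cor:hom} controls the noise of the last $O(L^2)$ units of time. The next lemma controls all older noise. It uses a smooth cutoff $\chi$, which removes the rare environments that are large near the point of observation.

\begin{lemma}\label{lem:tail}
Let $f$ be supported in $\B_1$. There is $\gamma>0$ with the following property. For all $K\ge1$, $L\ge4$ and large $j$ there is an $\F_0$-measurable $\chi$ with values in $[0,1]$ such that
\[
\PP(\chi\ne1)\le C/K+1/j,\qquad\E|\cD\chi|^2\le C/K,
\]
and such that $\alpha_s(y)=\E[\chi\la\sT_{s,0}\vp_y,|f_L|\ra|\F_s]$ satisfies, for all $t\ge1$,
\[
\limsup_{L\to\infty}\limsup_jL^{d-2}\int_{-\infty}^{-tL^2}\E|\alpha_s|_2^2\,ds\le C_Kt^{-\gamma}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: the cutoff.} Let $\delta>0$ depend only on $d$ and $p$; it is chosen in Step 3. Take a smooth $\chi_0$ with $1_{[0,1/2]}\le\chi_0\le1_{[0,1]}$ on $[0,\infty)$, and put
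\[
\cZ^*=\cZ_0+\sum_{i\ge0}\frac{2^{-i\delta}}{2^iL^2}\int_{-2^iL^2}^0\cZ_r\,dr,\qquad\chi=1_{\Omega_1}\chi_0(\cZ^*/K).
\]
Since $\E\cZ^*\le C$, the first bound holds. Up to an additive constant, $\cZ^*$ is an integral of variables $\E[\Psi(X_u(x))|\F_r]$ against a measure of bounded mass. By \eqref{young} and the Cauchy--Schwarz inequality, $|\cD\cZ^*|^2\le C\cZ^*\mathcal Y$, where $\mathcal Y$ is the same integral of $\E[a_u(x)|\cD X_u(x)|^2|\F_r]$. By Lemma \ref{lem:lin}(i), $\E\mathcal Y\le C$. This gives the second bound.

Write $w_r=\sT_{s,r}\vp_y$ as $w'_r+w''_r$, where $w'$ is the density of the particles that have never left $y+\B_L$. Split $\alpha=\alpha'+\alpha''$ accordingly, and put $T=tL^2$.

\textbf{Step 2: particles that have left.} Take first $(s,y)=(0,0)$. Up to the first reset,
\[
\partial_rw''=\Delta_n(aw'')+g,\qquad g=1_{\B_L^c}\,nJ_n(aw')\ge0,
\]
and $\int_u^\infty|g_r|_1dr\le|w'_u|_1\le1$ for all $u\ge0$. We claim that
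\[
G_nw''_r(x)\le C(L\vee|x|)^{2-d}.
\]
For $|x|\ge L/2$ this follows from $G_nw_r''\le G_nw_r\le G_n\vp$. For $|x|<L/2$ it follows from $G_nw_r''\le G_n\int_0^rg$, because $g$ vanishes on $\B_L$. Since
\[
\partial_r\la w'',G_nw''\ra=-2\la a,w''^2\ra+2\la g,G_nw''\ra,
\]
we obtain
\begin{equation}\label{left}
\int_T^\infty\la a,w''^2_r\ra\,dr\le C\big\la w_T,(L\vee|\cdot|)^{2-d}\big\ra .
\end{equation}
By \eqref{char}, $Y_T/L$ is asymptotically Gaussian with covariance $2Dt$ times the identity. So the expectation of \eqref{left} is at most $L^{2-d}(Ct^{1-d/2}+o(1))$, as $j\to\infty$ and then $L\to\infty$.

Return to general $(s,y)$. If $\chi>0$, then $\Omega_1$ occurs and $\cZ_0\le K$. Theorem \ref{thm:escape}(ii), applied to $w''$, gives
\[
\E\,\alpha_s''(y)^2\le C_KL^{-d}\,\E\int_0^1\la e_L,a_rw''^2_r\ra\,dr .
\]
Integrate over $s<-T$ and $y\in\R^d$. By stationarity in space and time, the result is at most $C_K$ times the expectation of \eqref{left}. This is the required bound for $\alpha''$.

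\textbf{Step 3: particles that have stayed.} Fix $s<-T$ and put $\ell=|s|/L^2\ge1$. We may assume that there is no reset in $(s,1]$, since otherwise $\alpha_s=0$. In particular, $\ell\le j\le n$. Define
\[
v(x)=\E\big[\chi\,1_{\{Y_r\in\B_{3L}\text{ for all }r\in[s,0]\}}\,\big|\,\F_s,\ Y_s=x\big],\qquad\nu=L^{-d}|v|_2^2 .
\]
Then $0\le v\le1_{\B_{3L}}$ and $\alpha_s'\le CL^{-d}\vp*v$. Hence $|\alpha'_s|_2^2\le CL^{-d}\nu$. It remains to prove that, almost surely,
\begin{equation}\label{stay}
\nu\le C_K\,\ell^{-1-\gamma}
\end{equation}
for some $\gamma\in(0,1/2]$. We may assume that $\nu\ge\ell^{-2}$. Then H\"older's inequality and $|v|_d\le|v|_2^{2/d}$ give
\begin{equation}\label{pot}
|G_nv|_\infty\le CL^2\nu^{1/d}+1/n\le CL^2\nu^{1/d}.
\end{equation}

Let $z$ solve \eqref{lin} with $z_s=v$ and with killing outside $\B_{3L}$. Then $|z_r|_1$ is nonincreasing, $G_nz_r\le G_nv$, and $L^d\nu=\E[\chi|z_0|_1\,|\,\F_s]$.

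Divide $[s,0]$ into $d$ equal intervals $I_i=[t_{i-1},t_i]$. Call a time $r$ \emph{good} if $\cZ_r\le K':=C_1K\ell^\delta$. Let $\chi_i$ be the indicator of the event that at least half of each of $I_1,\dots,I_i$ is good. It is $\F_{t_i}$-measurable. If $\chi>0$, then $\int_s^0\cZ_rdr\le CK\ell^\delta|s|$. So $\chi\le\chi_d$ when the constant $C_1$ is large enough. Put
\[
\mu_i=L^{-d}\,\E[\chi_i|z_{t_i}|_1\,|\,\F_s]\quad(1\le i\le d),\qquad\mu_0=L^{-d}|v|_1 .
\]
Then $\mu_0\le C$ and $\nu\le\mu_d$.

Let $\tilde z_r=\sT_{t_{i-1},r}z_{t_{i-1}}$, which dominates $z_r$. Since the mass of $z$ decreases,
\[
\chi_i|z_{t_i}|_1\le\chi_{i-1}\frac{2d}{|s|}\int_{I_i}1_{\{r\text{ good}\}}\int_{\B_{3L}}\tilde z_r\,dx\,dr ,
\]
with $\chi_0$ read as $1$ in this formula. Apply Jensen's inequality and Theorem \ref{thm:escape}(ii) at each good time $r$. Then use Lemma \ref{lem:lin}(i) and \eqref{pot}. We get
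\begin{align*}
(L^d\mu_i)^2&\le\frac{CK'^{p+1}L^d}{|s|}\,\E\Big[\chi_{i-1}\int_{t_{i-1}}^\infty\la a,\tilde z_r^2\ra dr\,\Big|\,\F_s\Big]\\
&\le\frac{CK'^{p+1}L^d}{|s|}\,L^2\nu^{1/d}\,L^d\mu_{i-1}.
\end{align*}
Thus $\mu_i^2\le C_K\ell^{-1+(p+1)\delta}\nu^{1/d}\mu_{i-1}$. After $d$ steps,
\[
\nu\le C_K\big(\ell^{-1+(p+1)\delta}\nu^{1/d}\big)^\kappa,\qquad\kappa=1-2^{-d}.
\]
Since $\kappa>d/(d+1)$, we have $\kappa/(1-\kappa/d)>1$. So \eqref{stay} holds if $\delta$ is small enough. Integrating \eqref{stay} over $s<-T$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $c_L(f)$ be a median of $\cR_L(f)$.

\textbf{Step 1: $\cR_L(f)-c_L(f)\to0$ in probability.} After rescaling $L$ we may assume that $f$ is supported in $\B_1$. Let $T=tL^2$ with $t\ge1$, and put
\begin{gather*}
\Theta=L^{d/2-1}\Big(\la X_0-\rho,f_L\ra-\int_{-T}^0\la e^{D|s|\Delta}f_L,dW_s\ra\Big)-c_L(f),\\
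F=\tanh\Theta .
\end{gather*}
By the Clark--Ocone formula,
\[
\Theta-\E[\Theta|\F_{-T}]=L^{d/2-1}\int_{-T}^0\big\la\E[\sP_{s,0}f_L|\F_s]-e^{D|s|\Delta}f_L,\,dW_s\big\ra .
\]
By \eqref{hom} and dominated convergence, this tends to zero in $L^2$ as $j\to\infty$ and then $L\to\infty$. Hence so does $F-\E[F|\F_{-T}]$.

For $s<-T$ we have $|\cD_{s,y}F|\le L^{d/2-1}\la\sT_{s,0}\vp_y,|f_L|\ra$. The Clark--Ocone formula for $\chi F$ therefore gives
\[
\big\|\E[\chi F|\F_{-T}]-\E[\chi F|\tau]\big\|_2^2\le2\E|\cD\chi|^2+2L^{d-2}\int_{-\infty}^{-T}\E|\alpha_s|_2^2\,ds .
\]
Since $|F-\chi F|\le1_{\{\chi\ne1\}}$, Lemma \ref{lem:tail} yields
\[
\limsup_{L\to\infty}\limsup_j\|F-\E[F|\tau]\|_2^2\le C/K+C_Kt^{-\gamma}.
\]
As $j\to\infty$, $\Theta$ converges in $L^2$ to a functional of $B$ alone. This functional differs from $\cR_L(f)-c_L(f)$ by $L^{d/2-1}\int_{-\infty}^{-T}\la e^{D|s|\Delta}f_L,dW_s\ra$, whose variance is at most $Ct^{1-d/2}$. Letting $t\to\infty$ and then $K\to\infty$, we find that the variance of $\tanh(\cR_L(f)-c_L(f))$ tends to zero. This variable has median zero, so the claim follows.

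\textbf{Step 2: test functions of mean zero.} A translate of $f$ gives the same law for $\cR_L$ as $f$ does. So by Step 1, $\cR_L(g)\to0$ in probability for all $g$ in the linear span $\mathcal N$ of differences of translates of test functions.

The space $\mathcal N$ contains every test function $g$ with $\int g=0$. This fact is due to Meisters \cite{Me}, and we include a short proof. Take $\psi\in C_c^\infty$ with $\sum_{m\in\Z^d}\psi(\cdot+m)=1$, and let $\bar g=\sum_mg(\cdot+m)$. Then $g-\psi\bar g\in\mathcal N$, so the class of $g$ modulo $\mathcal N$ depends only on $\bar g$. Let $z$ be a Diophantine vector. By Fourier series, $\bar g=h-h(\cdot+z)$ for some smooth periodic $h$. The function $\psi h-(\psi h)(\cdot+z)$ lies in $\mathcal N$ and has periodization $\bar g$.

\textbf{Step 3: centring.} For general $f$ put $m_L=L^{1-d/2}c_L(f)$. We have $f_{2L}-f_L=g_L$, where $g=2^{-d}f(\cdot/2)-f$ has mean zero. Steps 1 and 2 give $m_{2L}-m_L=o(L^{1-d/2})$. By the ergodic theorem, $m_L\to0$. Summing over dyadic scales gives $m_L=o(L^{1-d/2})$, that is, $c_L(f)\to0$. Hence $\cR_L(f)\to0$ in probability.

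By stationarity the same holds at any time in place of $0$. The remaining assertions follow from the covariance of the Gaussian field $\cU$. Its spatial Fourier transform at time lag $u$ is $\big|\int\vp(x)e^{ik\cdot x}dx\big|^2e^{-D|k|^2|u|}/(2D|k|^2)$.
\end{proof}

\section{Concluding remarks}

Let $\Phi(r)=|r|^{p-1}r$ and replace the noise by $\varepsilon W$. Rescaling $X$ and $t$ shows that the effective diffusivity at $\rho=0$ becomes
\[
\varepsilon^{2(p-1)/(p+1)}D(0).
\]
It is positive for every $\varepsilon>0$, although the deterministic equation has zero diffusivity at this state. By Theorem \ref{thm:vol}, $\rho=0$ is also the state selected by the Dirichlet attractors.

We close with the limits of what has been proved. Attraction is established in $L^1(\Omega)$ and for homogeneous data, which is weaker than the almost sure attraction of bounded sets available on a bounded domain. The convergence in Theorem \ref{thm:main} holds in probability. We obtain neither a rate nor the convergence of covariances, and the main obstacle is that we control only $p+1$ moments of $\eta^\rho$. For $d\le2$, solutions with the same mean still synchronize by Corollary \ref{cor:forget}, but there is no stationary state in our class. The anomalous growth predicted in \cite{BFLR} for $d=1$ is not addressed here.

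\begin{thebibliography}{99}
\small
\bibitem{BCK} Y. Bakhtin, E. Cator, K. Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{BRR} V. Barbu, M. R\"ockner, F. Russo, Stochastic porous media equations in $\R^d$, \emph{J. Math. Pures Appl.} 103 (2015).
\bibitem{BFLR} M. Bernard, A. A. Fedorenko, P. Le Doussal, A. Rosso, The stochastic porous medium equation in one dimension, arXiv:2501.10975.
\bibitem{BGLR} W.-J. Beyn, B. Gess, P. Lescot, M. R\"ockner, The global random attractor for a class of stochastic porous media equations, \emph{Comm. Partial Differential Equations} 36 (2011); arXiv:1010.0551.
\bibitem{BR} M. Biskup, P.-F. Rodriguez, Limit theory for random walks in degenerate time-dependent random environments, \emph{J. Funct. Anal.} 274 (2018).
\bibitem{CF} J. G. Conlon, A. Fahim, Strong convergence to the homogenized limit of parabolic equations with random coefficients, arXiv:1203.5345.
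\bibitem{DRRW} G. Da Prato, M. R\"ockner, B. L. Rozovskii, F.-Y. Wang, Strong solutions of stochastic generalized porous media equations: existence, uniqueness, and ergodicity, \emph{Comm. Partial Differential Equations} 31 (2006).
\bibitem{DGT} K. Dareiotis, B. Gess, P. Tsatsoulis, Ergodicity for stochastic porous media equations with multiplicative noise, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{Da} P. Dario, Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models, \emph{ALEA} 21 (2024).
\bibitem{DGR} A. Dunlap, C. Graham, L. Ryzhik, Stationary solutions to the stochastic Burgers equation on the line, \emph{Comm. Math. Phys.} 382 (2021).
\bibitem{FGS} F. Flandoli, B. Gess, M. Scheutzow, Synchronization by noise for order-preserving random dynamical systems, \emph{Ann. Probab.} 45 (2017).
\bibitem{FS} T. Funaki, H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
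\bibitem{G13} B. Gess, Random attractors for degenerate stochastic partial differential equations, \emph{J. Dynam. Differential Equations} 25 (2013).
\bibitem{GLR} B. Gess, W. Liu, M. R\"ockner, Random attractors for a class of stochastic partial differential equations driven by general additive noise, \emph{J. Differential Equations} 251 (2011).
\bibitem{GOS} G. Giacomin, S. Olla, H. Spohn, Equilibrium fluctuations for $\nabla\varphi$ interface model, \emph{Ann. Probab.} 29 (2001).
\bibitem{GLS} G. Grinstein, D.-H. Lee, S. Sachdev, Conservation laws, anisotropy, and ``self-organized criticality'' in noisy nonequilibrium systems, \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem{GL} Y. Gu, J. Li, Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{Me} G. H. Meisters, Translation-invariant linear forms and a formula for the Dirac measure, \emph{J. Funct. Anal.} 8 (1971).
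\bibitem{MO} J.-C. Mourrat, F. Otto, Anchored Nash inequalities and heat kernel bounds for static and dynamic degenerate environments, \emph{J. Funct. Anal.} 270 (2016).
\bibitem{NS} A. Naddaf, T. Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Nu} D. Nualart, \emph{The Malliavin Calculus and Related Topics}, 2nd ed., Springer, 2006.
\bibitem{PV} G. C. Papanicolaou, S. R. S. Varadhan, Diffusions with random coefficients, in \emph{Statistics and Probability: Essays in Honor of C. R. Rao}, North-Holland, 1982.
\bibitem{RRW} J. Ren, M. R\"ockner, F.-Y. Wang, Stochastic generalized porous media and fast diffusion equations, \emph{J. Differential Equations} 238 (2007).
\end{thebibliography}

\end{document}
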